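# Sharp critical decoupling for the paraboloid and Strichartz estimates on irrational tori

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the order of the $\ell^2$ decoupling constant for the paraboloid in $\mathbb R^{d+1}$, $d\ge3$, at the critical exponent $p=2+4/d$. For caps of width $1/N$ it is $(\log N)^{1/p}$. This replaces the factor $N^\varepsilon$ of Bourgain and Demeter by the optimal one, previously known for $d\le2$, and gives the critical Strichartz estimate with loss $(\log N)^{1/p}$ on every flat torus. Starting from the subcritical theorem of Wan and Yang, we use a sum-product argument to show that nearly extremal waves have isolated peaks. The dispersive estimate then counts these peaks.

## 1. Introduction

### 1.1. Main results

Put $n=d+1$ and $p=2+4/d$. For an integer $N\ge2$, divide $[0,1]^d$ into cubes $\theta$ of side $1/N$. Call $f=\sum_\theta f_\theta$ *admissible* if $f_\theta\in L^p(\mathbb R^n)$ and
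$$\operatorname{supp}\widehat{f_\theta}\subset\{(\xi,\tau):\xi\in\theta,\ |\tau-|\xi|^2|\le N^{-2}\}.$$
Let $D(N)$ be the least constant such that every admissible $f$ satisfies
$$\|f\|_p\le D(N)\Big(\sum_\theta\|f_\theta\|_p^2\Big)^{1/2}.\tag{1.1}$$

**Theorem 1.1.** *For every $d\ge3$ and $N\ge2$,*
$$D(N)\asymp_d(\log N)^{1/p}=(\log N)^{\frac d{2(d+2)}}.$$

The lower bound comes from Bourgain's example, and the upper bound is our contribution. It has the following periodic form, where $\mathbb T=\mathbb R/2\pi\mathbb Z$.

**Corollary 1.2.** *Let $d\ge3$ and let $Q$ be a positive definite real quadratic form on $\mathbb R^d$. For $N\ge2$,*
$$\Big\|\sum_{k\in\mathbb Z^d\cap[-N,N]^d}a_ke^{i(k\cdot x+tQ(k))}\Big\|_{L^p([0,2\pi]\times\mathbb T^d)}\le C_Q(\log N)^{1/p}\|a\|_{\ell^2},$$
*where $C_Q$ is locally bounded in $Q$.*

The corollary is sharp on the standard torus. We do not claim that it is sharp for each irrational $Q$, or that $N$ can be replaced by the number of frequencies.

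The proof uses the following recent theorem in dimensions $d$ and $d-1$.

**Theorem A** (Wan and Yang [WY], case of the paraboloid). *Let $d\ge2$ and $2\le p_0<2+4/d$. Then (1.1) holds with $p_0$ in place of $p$ and with a constant independent of $N$.*

### 1.2. Background and related developments

Bourgain [B1] found a logarithmic obstruction to the critical periodic Strichartz estimate. Bourgain and Demeter [BD] proved $D(N)\lesssim_\varepsilon N^\varepsilon$ in all dimensions. For the parabola, the loss was subsequently reduced as follows:
$$\underset{\text{[BD]}}{N^\varepsilon}\ \longrightarrow\ \underset{\text{[GMW]}}{(\log N)^C}\ \longrightarrow\ \underset{\text{[P]}}{(\log N)^{1/6}}.$$
For $d=2$, Lai and Xu [LX] obtained the optimal $(\log N)^{1/4}$. In these two dimensions $p$ is an even integer. For $d\ge3$ one has $2<p<4$, so the critical moment no longer counts solutions of equations. Theorem A removes the loss below $p$, but interpolation with it gives only $N^\varepsilon$ at $p$.

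On the standard torus, the sharp Strichartz estimate is due to Herr and Kwak [HK] for $d=2$ and to Deng, Fan, Guo, Guo and Luo [DFGGL] for $d=1$. Wei [W] deduced it in all dimensions from subcritical estimates, using congruences modulo primes. That argument requires rational dispersion. Wang and Xiong [WX] proved the loss $(\log N)^{1/2}$ on rectangular irrational tori of dimension two and raised the question of the optimal loss. Corollary 1.2 shows that in dimensions $d\ge3$ no flat torus has a larger loss than the standard one.

### 1.3. Overview of the proof

We prove a bilinear estimate in which $D(N)$ reappears with a small coefficient.

**Proposition 1.3.** *Let $d\ge3$ and $\kappa,\varepsilon>0$, and let $N$ be a power of two. Suppose that $f_1,f_2$ are admissible, that $\sum_\theta\|f_{i,\theta}\|_p^2\le1$, and that the two families of cubes are at distance at least $\kappa$. Then*
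$$\int\min(|f_1|,|f_2|)^p\le\varepsilon D(N)^p+C_{d,\kappa,\varepsilon}\log N.$$

When a level set is sparse, the dispersive estimate makes its peaks almost orthogonal. A stopping argument then charges the peaks to the $O(\log N)$ dyadic spatial scales, at bounded cost per scale. Sparse sets were used to remove losses by Tao [T].

The main task is to show that the other level sets contribute little. We follow the amplitude of a nearly extremal wave as its frequency cubes are subdivided. A concavity inequality produces a range of scales in which the amplitude obeys a power law. In this range the level set almost attains equality in the Loomis–Whitney inequality for many directions. The subspaces attaining equality are closed under sums and intersections, like the critical subspaces of [BCCT]. Their slopes therefore form an approximate subfield of $\mathbb R$. As in Bourgain's ring theorem [B2], this forces the largest possible exponent in the power law, which means that the level set is sparse.

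## 2. Proof of the main theorem

From now on $d\ge3$, $\gamma=2/d$ and $q=p/2=1+\gamma$. Logarithms have base two, $\lambda$ ranges over $2^{\mathbb Z}$, and constants may depend on $d$. The *spectrum* of a function is the support of its Fourier transform. For a ball or box $B$, let $\varphi_B$ be an affine image of a fixed Schwartz function, with $|\varphi_B|\ge1$ on $B$ and spectrum in the dual of $B$, centered at the origin.

Let $\sigma$ be a cube with center $c_\sigma$ and side $\delta$. A function is *adapted to $\sigma$* if on its spectrum
$$|\xi-c_\sigma|\lesssim\delta,\qquad|\tau-|\xi|^2|\lesssim\delta^2.$$
Decoupling inequalities extend, up to constants, to functions adapted to boundedly overlapping cubes of equal size. To see this, split the cubes into $O(1)$ classes, each fitting into distinct cubes of a translated coarser grid, and use Galilean invariance.

It therefore suffices to prove the upper bound when $N$ is a power of two. Along these values, $D=D(N)$ is finite, and it is nondecreasing by parabolic rescaling. For an admissible $f$ and a dyadic cube $\sigma$, write
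$$f_\sigma=\sum_{\theta\subset\sigma}f_\theta,\qquad m_\sigma=\sum_{\theta\subset\sigma}\|f_\theta\|_p^2,\qquad\text{so that}\quad\|f_\sigma\|_p^2\le D^2m_\sigma.$$
We call $m_\sigma$ the *mass* of $\sigma$ and omit cubes of mass zero.

### 2.1. Reduction of Theorem 1.1 to Proposition 1.3

*Proof of the upper bound in Theorem 1.1.* Suppose that $D^p/\log N\to\infty$ along a sequence. Consider two admissible functions, of total masses $m_1,m_2$, whose families of cubes are separated by a fixed multiple of the diameter of their union. Rescaling, Proposition 1.3 and Hölder's inequality give, uniformly,
$$\int|f_1|^{p-2}|f_2|^2\le o(1)D^pm_1^{\gamma}m_2.\tag{2.1}$$
Here we normalized the masses and used $y^{p-2}z^2\le\min(y,z)^{p-2}\max(y,z)^2$.

Choose $f$ of total mass one with $\|f\|_p=(1-o(1))D$. Since $\|f\|_p\le1+D\sqrt{1-m_\theta}$, we have $\max m_\theta=o(1)$. Place the mass $m_\theta$ at $c_\theta$, and let $B(c,r)$ be a smallest closed ball of mass at least $c_d$. If $c_d$ is small, a covering argument shows that $B(c,3r)$ has mass at most $1/2$. Also $rN\to\infty$.

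Fix a small $\kappa>0$. Between the radii $r$ and $2r$ there is a shell of thickness $\kappa r$ and mass at most $\kappa$. Let $f'$ and $f''$ be the parts of $f$ inside and outside this shell. The mass $m'$ of $f'$ lies in $[c_d,1/2]$.

Write $f''=\sum_{j\ge0}f''_j$, where $f''_0$ collects the centers with $|c_\theta-c|\le8r$, and $f''_j$ those with $2^{j+2}r<|c_\theta-c|\le2^{j+3}r$. For $j\ge1$, the spectrum of $f'f''_j$ satisfies $|\xi-2c|\asymp2^jr$. The Littlewood–Paley inequality, Hölder's inequality and (2.1) imply
$$\|f'f''\|_q^q\lesssim\int|f'|^q\Big(\sum_j|f''_j|^2\Big)^{q/2}\le\Big(\sum_j\int|f'|^{p-2}|f''_j|^2\Big)^{p/4}\|f'\|_p^{p(1-p/4)}=o(D^p).$$
Since $|y+z|^p\le|y|^p+|z|^p+C|yz|(|y|+|z|)^{p-2}$, we conclude that
$$1\le\big((m')^q+(1-m')^q\big)^{1/p}+\sqrt\kappa+o(1).$$
This is false for small $\kappa$. ∎

*Proof of Corollary 1.2 and of the lower bound.* Write $Q(k)=|Uk|^2$ and $\xi_k=Uk/(CN)$. These points lie in a bounded set and are $\gtrsim_Q1/N$ separated. Apply (1.1) to the adapted functions $a_k\varphi_B(x)e^{2\pi ix\cdot(\xi_k,|\xi_k|^2)}$, where $B$ is a ball of radius $C_QN^2$. A linear change of variables and spatial periodicity give the corollary.

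Taking the $\xi_k$ to be the centers of the cubes $\theta$, the same argument bounds the Strichartz constant of the standard torus by $O(D(N))$. That constant is $\gtrsim(\log N)^{1/p}$ by Bourgain's example; see [W, Theorem 1.2]. ∎

### 2.2. Local densities and key estimates

For $x=(x',x_n)$ and a cube $\sigma$ of side $\delta$, put
$$\|x\|_\sigma=\delta|x'+2x_nc_\sigma|+\delta^2|x_n|,\qquad T_\sigma=\{\|x\|_\sigma\le1\},\qquad\omega_\sigma(x)=\frac{(1+\|x\|_\sigma)^{-10n}}{|T_\sigma|}.$$
Then $\|x\|_\sigma\lesssim\delta|x|$, and $\|x\|_{\sigma'}\lesssim\|x\|_\sigma$ if $\sigma'\subset\sigma$. Define $\omega_\sigma^0$ in the same way with exponent $-2n$.

In the rest of this section and in Section 3, $f$ is admissible with total mass at most one, and
$$g=\sum_\theta|f_\theta|^2*\omega_\theta^0.$$
Thus $\|g\|_q\lesssim1$, and $g$ varies by a bounded factor on balls of radius $N$.

**Lemma 2.1.** *For $H\ge1$ and $\varepsilon>0$,*
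$$\sum_\lambda\lambda^p\big|\{|f|\ge\lambda,\ Hg>\lambda^2\}\big|\lesssim_\varepsilon H^\varepsilon.$$

**Lemma 2.2.** *There are $\varepsilon_0\in(0,1)$ and $b_0\ge1$, depending only on $d$, with the following property. Let $R_0\ge2$, $R_{i+1}=R_i^2$ and $(\log N)^{b_0}\le R_I\le N$. Suppose that $Z_\lambda\subset\{|f|\ge\lambda\}$ and*
$$|Z_\lambda\cap B(x,R_i)|\lesssim R_i^{\varepsilon_0}\qquad(x\in Z_\lambda,\ 0\le i\le I).$$
*Then $\sum_\lambda\lambda^p|Z_\lambda|\lesssim R_0\log N+R_0^{-\varepsilon_0}D^p$.*

For a symmetric convex body $K$, define the local density
$$\rho_K^E(x)=\frac{|E\cap(x+K)|}{|K|}.$$
Given $f_1,f_2$ as in Proposition 1.3, form $g$ from $f_1$ and set
$$E_\lambda=\{\lambda\le\min(|f_1|,|f_2|)<2\lambda\},\qquad\beta_x(a)=-\log\rho^{E_\lambda}_{B(0,2^a)}(x)\quad(x\in E_\lambda).$$
The point $x$ is *sparse at $a$* if $\beta_x(a)>(n-\varepsilon_0)a$.

**Proposition 2.3.** *There is $A=A(d,\kappa)\ge1$ such that the following holds whenever $A^2\le a\le\log N$. Let $X_\lambda$ consist of the points $x\in E_\lambda$ for which*

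(a) $\max\{\beta_x(a/4),\beta_x(a/2),\beta_x(a)\}\ge A\log a$;

(b) *$x$ is not sparse at $a/2$;*

(c) $2^{A\beta_x(a/2)}g(x)\le\lambda^2$.

*Then $\sum_\lambda\lambda^p|X_\lambda|\le a^{-1}D^p$.*

The two lemmas are proved in Section 3 and the proposition in Section 4.

### 2.3. Proof of Proposition 1.3

Fix $a_0$ large in terms of $A$ and $\varepsilon$. We may assume that $N$ is large in terms of $a_0$. Consider the scales $a=2^{-j}\log N\ge a_0$, $j\ge0$, and let $a_1<2a_0$ be the smallest. Put $R_0=2^{a_1/2}$, and take $I$ minimal with $R_I\ge(\log N)^{b_0}$. Finally, let
$$H=(\log N)^{A^2+2nAb_0}.$$

By Lemma 2.1, the points of $E_\lambda$ with $Hg>\lambda^2$ contribute $O_A(\log N)$ to $\sum\lambda^p|E_\lambda|$. By Lemma 2.2, the points that are sparse at $\log R_i$ for all $i\le I$ contribute $O(R_0\log N+R_0^{-\varepsilon_0}D^p)$.

We claim that every remaining point $x$ satisfies (a)–(c) at one of our scales. Let $a\le2\log R_I$ be the first scale such that $x$ is not sparse at $a/2$. Then (b) holds, and so does (c), because $2^{A\beta_x(a/2)}\le R_I^{nA}\le H$. If $a>a_1$, sparseness at $a/4$ gives (a).

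It remains to consider the case in which (a) fails at $a_1$. Local orthogonality gives $\lambda^2|E_\lambda\cap B(x,N)|\lesssim N^ng(x)$. Hence $\beta_x(\log N)\ge\log H-C$, and (a) holds at $\log N$. At the first scale $a'>a_1$ where (a) holds, we have $\beta_x(a'/2)<A\log a'$. This implies (b) and (c) at $a'$, proving the claim.

By Proposition 2.3, the remaining points contribute at most $2a_0^{-1}D^p$. The choice of $a_0$ completes the proof. ∎

## 3. Low levels and sparse level sets

### 3.1. Weighted decoupling and pruning

Fix $p_1$ with $p<p_1<2+4/(d-1)$. A *slab* is a family of dyadic cubes of a common side $\delta$ whose centers lie within $\delta$ of a hyperplane. A positive function $G$ is *tempered on $\sigma$* if
$$G(x+y)\lesssim(1+\|y\|_\sigma)^{10n}G(x).$$

**Lemma 3.1.** *Let $\phi_\sigma$ be adapted to dyadic cubes of side $2^{-k}$.*

(i) *If the cubes lie in $O(1)$ slabs, then $\|\sum\phi_\sigma\|_{p_1}^2\lesssim\sum\|\phi_\sigma\|_{p_1}^2$.*

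(ii) *If $2\le p_0<p$, each $G_\sigma$ is tempered on $\sigma$, and $G=\sum G_\sigma$, then*
$$\int\Big|\sum\phi_\sigma\Big|^{p_0}G^{1-p_0/2}\le(2+k)^{C(p_0)}\sum\int|\phi_\sigma|^{p_0}G_\sigma^{1-p_0/2}.$$

*Proof.* For (i), a rotation and a Galilean transformation put a slab in $|\xi_d|\lesssim2^{-k}$. Fix $x_d$, apply Theorem A in dimension $d-1$, and use Minkowski's inequality.

For (ii) we follow the iteration behind refined decoupling in [GIOW]. Group the cubes into cubes $\tau$ of side $2^{-\lfloor k/2\rfloor}$, and let $\phi_\tau,G_\tau$ be the corresponding sums. If $B=B(x_B,2^k)$, then $\varphi_B\phi_\tau$ is adapted to $\tau$. Theorem A and Hölder's inequality give
$$G(x_B)^{1-p_0/2}\int_B\Big|\sum\phi_\tau\Big|^{p_0}\lesssim\sum_\tau G_\tau(x_B)^{1-p_0/2}\|\varphi_B\phi_\tau\|_{p_0}^{p_0}.$$
Sum over a boundedly overlapping cover by such balls. Temperedness yields (ii) for the cubes $\tau$ with a bounded constant. Now rescale each $\tau$ and repeat. Rescaling preserves the hypotheses on $\phi_\sigma$ and $G_\sigma$, and $O(\log(2+k))$ steps reach the trivial case $k\le1$. ∎

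We also use a form of the pruning procedure of [GMW]. Let $\psi_\sigma\ge0$ be an affine image of a fixed Schwartz function, with integral one and spectrum in the dual of $T_\sigma$. If $\phi$ is adapted to $\sigma$ and $Y$ is measurable, then $(\mathbf 1_Y*\psi_\sigma)\phi$ is adapted to $\sigma$. With $F=|\phi|^2*\omega_\sigma$, we have
$$|(\mathbf 1_Y*\psi_\sigma)\phi|^2\lesssim(\mathbf 1_YF)*\omega_\sigma.\tag{3.1}$$
This follows from $0\le\mathbf 1_Y*\psi_\sigma\le1$ and $|\phi(x)|^2\lesssim F(x)\lesssim(1+\|x-y\|_\sigma)^{10n}F(y)$.

Put $F_\theta=m_\theta^{-1}|f_\theta|^2*\omega_\theta$, so that $\|F_\theta\|_q\lesssim1$. Pruning with $Y=\{F_\theta\le y\}$ and its complement gives $f=f^{\le y}+f^{>y}$. By (3.1) and Theorem A,
$$|f_\theta^{\le y}|^2\lesssim m_\theta y,\qquad\|f^{>y}\|_{p_0}^{p_0}\lesssim_{p_0}\sum_\theta m_\theta\int_{F_\theta>y}F_\theta^{p_0/2}\quad(2\le p_0<p).\tag{3.2}$$

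*Proof of Lemma 2.1.* Take $y=\lambda^2H^{-q}$. Chebyshev's inequality and (3.2) give
$$\sum_\lambda\lambda^p|\{|f^{>y}|\ge\lambda/2\}|\lesssim_{p_0}H^{q(p-p_0)/2}.$$
On a cube of side $N$, local orthogonality bounds the mean of $|f^{\le y}|^2$ by $O(y)$. Therefore
$$\sum_\lambda\lambda^p|\{|f^{\le y}|\ge\lambda/2,\ Hg>\lambda^2\}|\lesssim H^{-q}\sum_\lambda\lambda^p|\{Hg\gtrsim\lambda^2\}|\lesssim1.$$
Choose $p_0$ close to $p$. ∎

### 3.2. The square function of a diffuse family

A family of equal dyadic cubes is *$\eta$-diffuse* if every slab in it has mass at most $\eta$. Any family of total mass at most one becomes $\eta$-diffuse after the greedy deletion of at most $1/\eta$ slabs. The next lemma is an overlap estimate of the kind used in [GMW, WY].

**Lemma 3.2.** *There is $c_0\in(0,1]$ such that, for every $\eta$-diffuse family $\mathcal S$ of cubes of side $\delta\ge1/N$,*
$$\sum_{\sigma\in\mathcal S}|f_\sigma|^2*\omega_\sigma\le Cg+\Xi,\qquad\Xi\ge0,\qquad\|\Xi\|_q\lesssim\eta^{c_0}D^2.$$

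*Proof.* Split $|f_\sigma|^2*\omega_\sigma$ with a smooth Fourier cutoff that equals one for $|\xi|\le1/N$ and vanishes for $|\xi|\ge2/N$. The low part involves only products $f_\theta\overline{f_{\theta'}}$ of nearby cubes. It is $O(\sum_{\theta\subset\sigma}|f_\theta|^2*\omega_\theta^0)$, since $\|x\|_\theta\lesssim\|x\|_\sigma$ and $\omega_\sigma$ decays sufficiently fast.

Write the high part as $m_\sigma\phi_\sigma$. Then $\|\phi_\sigma\|_q\lesssim D^2$, and its spectrum lies in the cone $|\tau-2c_\sigma\cdot\xi|\le C\delta|\xi|$. Let $\Pi_\sigma$ be a smooth homogeneous multiplier equal to one near this cone and supported in a slightly wider one. These multipliers are linear images of a single Mikhlin multiplier. Hence, for $1<r<\infty$ and arbitrary functions $\phi_\sigma$,
$$\Big\|\sum m_\sigma\Pi_\sigma\phi_\sigma\Big\|_r^r\lesssim_r\sum m_\sigma\|\phi_\sigma\|_r^r.$$
The cones containing a given frequency correspond to $O(1)$ slabs. For $r=2$, Plancherel's theorem therefore improves the constant to $O(\eta)$. Interpolate between $r=2$ and some $r\in(1,q)$. ∎

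### 3.3. Proof of Lemma 2.2

Take $\varepsilon_0=c_0/32$ and $b_0=8/c_0$.

*Step 1. Removal of heavy cubes.* For each $i$, let $M\asymp R_i^{1/2}$ be a power of two with $M^2\le R_i$. Write $f=f_i^\sharp+f_i^\flat$, where $f_i^\sharp$ collects the cubes of side $1/M$ with mass greater than $M^{1/2-d}$. There are at most $M^{d-1/2}$ of them. On a ball $B$ of radius $R_i$, Bernstein's inequality and $2(d+2)/p=d$ give
$$\sup_B|f_i^\sharp|^2\lesssim M^{-1/2}\sum_\sigma\|\varphi_Bf_\sigma\|_p^2.$$
Summing over a cover by such balls, we obtain
$$\sum_\lambda\lambda^p|Z_\lambda\cap\{|f_i^\sharp|\ge\lambda/2\}|\lesssim R_i^{\varepsilon_0}\sum_B\sup_B|f_i^\sharp|^p\lesssim R_i^{\varepsilon_0-1/4}D^p.$$
We may thus assume that $|f_i^\flat|\ge\lambda/2$ on $Z_\lambda$ for all $i$. The cubes of $f_i^\flat$ form an $O(R_i^{-1/4})$-diffuse family $\mathcal S_i$.

*Step 2. A stopping rule.* Fix $\lambda$, and let $r$ run through $R_0,2R_0,4R_0,\ldots$ up to $N^2$. Starting from $Z^{R_0}=Z_\lambda$, define
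$$V_r(x)=r^{-d/2}|Z^r\cap B(x,r)|,\qquad Z^{2r}=\Big\{x\in Z^r:\sum_{r'\le r}V_{r'}(x)\le1\Big\}.$$
Let $Z^\infty$ be the last set and put $P=R_0^{\varepsilon_0}$. By construction,
$$|Z_\lambda\setminus Z^\infty|\le\sum_r\int_{Z^r}V_r,\qquad\sup_{x\in Z^r}\int_{Z^r\cap B(x,r/2)}\frac{dy}{(1+|x-y|)^{d/2}}\lesssim P.\tag{3.3}$$

A smooth cutoff to the $O(1/r)$-neighborhood of the truncated paraboloid has kernel $O(r^{-1}(1+|x|)^{-d/2})$. If $\phi$ has spectrum in this neighborhood and $B$ has radius $r/4$, then $TT^*$, Schur's test and (3.3) give
$$\int_{Z^r\cap B}|\phi|^2\lesssim Pr^{-1}\|\varphi_B\phi\|_2^2.\tag{3.4}$$

*Step 3. The stopped points.* Take the largest $i\le I$ with $R_i\le r$, and put
$$\Gamma_B=r^{-n}\sum_{\sigma\in\mathcal S_i}\|\varphi_Bf_\sigma\|_2^2.$$
From (3.3), and from (3.4) with $\phi=f_i^\flat$, we get
$$|Z^r\cap B|\lesssim Pr^{d/2}\min\{1,r^{d/2}\Gamma_B\lambda^{-2}\}.$$
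Cover $\mathbb R^n$ by balls $B$ with bounded overlap. Then $\int_{Z^r}V_r\lesssim r^{-d/2}\sum_B|Z^r\cap B|^2$. Since $2<p<4$, we have $\sum_\lambda\lambda^p\min\{1,y\lambda^{-2}\}^2\lesssim y^q$. Hence, by Lemma 3.2,
$$\sum_\lambda\lambda^p\int_{Z^r}V_r\lesssim P^2r^n\sum_B\Gamma_B^q\lesssim P^2\Big\|\sum_{\mathcal S_i}|f_\sigma|^2\Big\|_q^q\lesssim P^2\big(1+R_i^{-c_0/4}D^p\big).$$
Each $i$, including $i=I$, occurs for $O(R_i^{c_0/8})$ values of $r$. The sum over $r$ is therefore $O(P^2\log N+R_0^{-\varepsilon_0}D^p)$.

*Step 4. The surviving points.* Take $y=c\lambda^2N^{-d}$ with $c$ small. By (3.2), $|f^{\le y}|\le\lambda/2$ everywhere. Applying (3.4) to $f^{>y}$ with $r\asymp N^2$ gives
$$\lambda^2|Z^\infty|\lesssim PN^{-2}\sum_\theta m_\theta\int_{F_\theta>y}F_\theta.$$
Multiply by $\lambda^{p-2}$ and sum over $\lambda$. Since $d\gamma=2$, the result is $O(P)$. ∎

## 4. The structure of nearly extremal waves

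### 4.1. Density inequalities

**Lemma 4.1.** *Let $E,E^+$ have finite measure, let $K,K'$ be symmetric convex bodies, and write $\rho=\rho^E$. For $\phi\ge0$,*
$$\int_E\frac\phi{\rho_K}\lesssim\int\sup_{x+K}\phi\,dx.\tag{4.1}$$
*Moreover,*
$$\int_E\frac{\rho_{K'}^{E^+}}{\rho_K}\lesssim_C|E^+|\quad\text{if }K\subset CK',\qquad\qquad\int_E\frac{\rho_K\,\rho_{K'}}{\rho_{K\cap K'}\,\rho_{2(K+K')}}\lesssim|E|.\tag{4.2}$$

*Proof.* Cover $\mathbb R^n$ by boundedly overlapping translates $K_j$ of $K/2$. On $K_j$ we have $\rho_K\ge|E\cap K_j|/|K|$, which gives (4.1). The first inequality in (4.2) follows by taking $\phi=\rho_{K'}^{E^+}$.

For the second, write the numerator as an integral over $y\in E\cap(x+K)$ and $y'\in E\cap(x+K')$. Then $\rho_{2(K+K')}(x)\gtrsim\rho_{K+K'}(y)$. For fixed $y,y'$, the point $x$ lies in a translate of $2(K\cap K')$. By (4.1), integration in $x$ contributes $O(|K\cap K'|/\rho_{K+K'}(y))$. Integrating over $y'\in E\cap(y+K+K')$ and then over $y$, we obtain the bound
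$$C|E|\,\frac{|K\cap K'|\,|K+K'|}{|K|\,|K'|}.$$
The last fraction is at most $\binom{2n}n$ by the Rogers–Shephard inequality [RS]. ∎

### 4.2. Cascades

In the rest of the paper all objects depend on an index tending to infinity, and we pass to subsequences freely. There are parameters $a\ge2$, $L>0$ and $J\in2^{\mathbb N}$ with
$$J\to\infty,\qquad J\log a=o(L),\qquad L=O(a).$$
We write $X\lessapprox Y$ for $X\le2^{o(L)}Y$. Thus factors $a^{O(J)}$ are harmless. Factors $2^{\varepsilon a}$ need not be harmless, because $L/a$ may tend to zero.

Fix a dyadic rational $t_*\in(0,1]$. The *levels* are the numbers $t\in J^{-1}\mathbb Z\cap(0,t_*]$. Level $t$ has a family $\mathcal Q_t$ of dyadic cubes with a common side $\asymp2^{-ta}$. The cubes carry positive additive masses $m_\sigma$, of total at most one.

A *cascade* is specified by adapted functions $\tilde h_\sigma\in L^p$ at level $t_*$ and by amplitudes $\Lambda_t=2^{O(L)}$. Working from fine to coarse levels, define for $\sigma\in\mathcal Q_t$
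$$Y_\sigma=\{\Lambda_t^2\le m_\sigma^{-1}|\tilde h_\sigma|^2*\omega_\sigma<4\Lambda_t^2\},\qquad\chi_\sigma=\mathbf 1_{Y_\sigma}*\psi_\sigma,\qquad h_\sigma=\chi_\sigma\tilde h_\sigma.$$
At the next coarser level put $\tilde h_\tau=\sum_{\sigma\subset\tau}h_\sigma$. The *output* $h$ is the sum of the $h_\sigma$ at level $1/J$. Since $a/J\to\infty$, all these functions are adapted with uniform constants. By (3.1),
$$|h_\sigma|^2\lesssim m_\sigma\Lambda_t^2\,\mathbf 1_{Y_\sigma}*\omega_\sigma.\tag{4.3}$$

Keeping the multipliers $\chi$ fixed, we may start this procedure with any adapted functions in place of the $h_\sigma$ at level $t$. This defines a linear map $\mathcal C$ to the output. Since $0\le\chi\le1$, both parts of Lemma 3.1 can be applied level by level. They hold with $\mathcal C(\phi_\sigma)$ in place of $\sum\phi_\sigma$ and with constants $\lessapprox1$.

Put $\mathcal E_t=\Lambda_t^p\sum_{\mathcal Q_t}m_\sigma|Y_\sigma|$. The cascade is *sharp on $E$* if $0<|E|<\infty$ and
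$$|h|\gtrapprox1\ \text{ on }E,\qquad\mathcal E_{t_*}\lessapprox|E|.$$
Its *profile* is defined at dyadic rationals by
$$u(t)=\lim L^{-1}\log\Lambda_t^{-2},\qquad u(0)=0.$$

**Lemma 4.2.** *Consider a cascade that is sharp on $E$.*

(i) *Uniformly over levels $t\le t'$, we have $|E|\lessapprox\mathcal E_t\lessapprox|E|$ and $\Lambda_{t'}\lessapprox\Lambda_t\lessapprox1$. In particular, $u$ is nondecreasing.*

(ii) *For dyadic $0\le t_0<t_1\le t_*$, the function $u(t_0+\cdot)-u(t_0)$ on $[0,t_1-t_0]$ is the profile of a sharp cascade.*

*Proof.* For $2\le p_0<p$, the definition of $Y_\sigma$ gives $\Lambda_t^{p_0}m_\sigma^{p_0/2}|Y_\sigma|\lesssim\|\tilde h_\sigma\|_{p_0}^{p_0}$. Theorem A and (4.3) therefore imply
$$|E|\lessapprox\Lambda_t^{p_0-p}\mathcal E_t\lessapprox\Lambda_{t'}^{p_0-p}\mathcal E_{t'}.$$
Letting $p_0\to p$ proves the first assertion in (i). Taking $p_0=2$ proves the second.

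For (ii), we may assume $t_0>0$. Since $\mathcal E_{t_1}\lessapprox\mathcal E_{t_0}$, there is $\sigma\in\mathcal Q_{t_0}$ with $|Y_\sigma|>0$ whose descendants contribute $\lessapprox\Lambda_{t_0}^pm_\sigma|Y_\sigma|$ to $\mathcal E_{t_1}$. Rescale $\sigma$ to the unit cube, divide the masses by $m_\sigma$, and divide the functions by $m_\sigma^{1/2}\Lambda_{t_0}$.

Let $h'$ and $Y$ be the images of $\tilde h_\sigma$ and $Y_\sigma$. The new cascade has output $h'$ and final energy $\lessapprox|Y|$. Also $\int|h'|^2(\mathbf 1_Y*\omega)\ge|Y|$, where $\omega$ is the weight of the unit cube. Thus $E'=\{|h'|\ge c\}$ satisfies, for small $c$,
$$|Y|\lesssim\int_{E'}|h'|^2\le|E'|^{1-2/p_0}\|h'\|_{p_0}^2,\qquad\|h'\|_{p_0}^{p_0}\lessapprox2^{C(p-p_0)L}|Y|.$$
Letting $p_0\to p$ gives $|E'|\gtrapprox|Y|$. ∎

Fix a cascade that is sharp on $E$, and write
$$B_t=B(0,2^{ta}),\qquad\nu_x(K)=-L^{-1}\log\rho_K^E(x).$$
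A subset of $E$ is *large* if its measure is $\gtrapprox|E|$. An inequality holds *generically* if every large set has a large subset on which it holds with error $o(1)$. Finitely many generic inequalities can be imposed together. By (4.2) and Markov's inequality, generically
$$\nu(K)\le\nu(K')\quad\text{if }K\subset CK',\qquad\quad\nu(K\cap K')+\nu(K+K')\le\nu(K)+\nu(K').\tag{4.4}$$
In the next three statements, $s,t,t'$ are fixed dyadic rationals in $(0,t_*]$.

**Lemma 4.3.** *Uniformly in $x\in\mathbb R^n$,*
$$\nu_x(B_t)\ge u(t)+\gamma u(t/2)-o(1).$$

*Proof.* Let $B=x+B_t$. At level $t/2$, the functions $\varphi_Bh_\sigma$ are adapted and have output $\varphi_Bh$. Lemma 3.1(ii) with $G_\sigma=m_\sigma$, together with (4.3), gives
$$|E\cap B|\lessapprox\Lambda_{t/2}^{p_0-2}\sum_{\mathcal Q_{t/2}}\|\varphi_Bh_\sigma\|_2^2.$$
Apply Plancherel's theorem at each level from $t/2$ to $t$. The last sum is $\lessapprox\sum_{\mathcal Q_t}\|\varphi_Bh_\sigma\|_2^2\lesssim\Lambda_t^2|B|$. Let $p_0\to p$. ∎

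Put $c_1=(p_1-p)/(4p_1)$.

**Lemma 4.4.** *Let $E'$ be large and $s\le t$. Let $\mathcal S$ be either $\mathcal Q_t$ or, if $u(s)>0$, the cubes of $\mathcal Q_t$ whose ancestors survive the deletion of at most $2^{c_1u(s)L}$ slabs from $\mathcal Q_s$. Then*
$$\sum_{\sigma\in\mathcal S}m_\sigma\,\mathbf 1_{Y_\sigma}*\omega_\sigma\gtrapprox1\tag{4.5}$$
*on a large subset of $E'$. There is also a set $\mathcal P\subset E'\times\mathcal S$, of $dx\otimes m$ measure $\gtrapprox|E|$, on which*
$$\nu_x(T_\sigma)\le qu(t)+o(1).\tag{4.6}$$

*Proof.* By Lemma 3.1(i), the output of the deleted cubes has $p_1$-th moment
$$\lessapprox2^{c_1p_1u(s)L}\Lambda_s^{p_1-p}|E|\lessapprox2^{-(p_1-p)u(s)L/4}|E|.$$
Hence the output $h_{\mathcal S}$ of the other cubes satisfies $|h_{\mathcal S}|\gtrapprox1$ on at least half of $E'$.

Apply Lemma 3.1(ii) with $G_\sigma=m_\sigma\Lambda_t^2w_\sigma$, where $w_\sigma=\mathbf 1_{Y_\sigma}*\omega_\sigma$, omitting null $Y_\sigma$. By (4.3),
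$$\int|h_{\mathcal S}|^{p_0}G^{1-p_0/2}\lessapprox\sum\int G_\sigma\lessapprox\Lambda_t^{2-p}|E|.$$
Letting $p_0\to p$, we find that $G\gtrapprox\Lambda_t^2$ on a large subset of $E'$. This is (4.5).

The measure $w_\sigma\,dx\otimes m$ therefore gives $E'\times\mathcal S$ mass $\gtrapprox|E|$. By (4.1), the integral of $1/\rho_{T_\sigma}^E$ against it is $\lesssim\sum m_\sigma|Y_\sigma|\lessapprox\Lambda_t^{-p}|E|$. Markov's inequality and $w_\sigma\lesssim1$ give (4.6). ∎

In particular, (4.4) and Lemma 4.3 show that generically
$$u(t)\le\nu(B_t)\le qu(t).\tag{4.7}$$

Let $v_\sigma=(-2c_\sigma,1)$ be the direction of $T_\sigma$. Call $n$ cubes *$\delta$-independent* if each center is at distance at least $\delta$ from the affine span of the others. The determinant of their directions then has modulus $\gtrsim\delta^d$.

**Corollary 4.5.** *If $u(s)>0$, $s\le t$ and $t'\le2t-ds$, then generically*
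$$u(t')+\gamma u(t'/2)\le\nu(B_{t'})\le(3+\gamma)u(t)-2u(t/2).\tag{4.8}$$

*Proof.* Given a large set, apply Lemma 4.4 after making $\mathcal Q_s$ $\eta$-diffuse, where $\eta=2^{-c_1u(s)L}$. By Hölder's inequality, the tuples $(x,\sigma_1,\ldots,\sigma_n)$ with all $(x,\sigma_i)\in\mathcal P$ have measure $\gtrapprox|E|$. The $n$-tuples of cubes that are not $2^{-sa}$-independent have mass $O(\eta)$. We can therefore fix an independent tuple for which (4.6) holds on a common large set.

Each $T_{\sigma_i}$ contains $cB_t$, and their sum contains $cB_{t'}$. By (4.4),
$$\nu(B_{t'})\le nq\,u(t)-d\,\nu(B_t)+o(1)$$
on a large subset. Now use Lemma 4.3, $nq-d=3+\gamma$ and $d\gamma=2$. ∎

### 4.3. Linear profiles

The following lemma is the only arithmetic ingredient. Its dichotomy is that of Guth, Katz and Zahl [GKZ], who adapted an argument of Garaev.

**Lemma 4.6.** *Let $\mathcal A\subset[0,1]$ have $M\ge2$ elements and smallest gap $\varrho$. There is $\mathcal A'\subset[0,1]$ with $\asymp M^2$ elements and smallest gap $\gtrsim\varrho/M$. Each element of $\mathcal A'$ is obtained from $\mathcal A\cup\{1\}$ by $O(1)$ arithmetic operations, with all divisors of modulus at least $\varrho$.*

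*Proof.* Let $\mathcal R$ be the set of ratios $(a_1-a_2)/(a_3-a_4)$ with $a_i\in\mathcal A$ and $a_3\ne a_4$. The set $\mathcal R_0=\mathcal R\cap[0,1]$ contains $0$ and $1$.

Suppose that some $b'\in\frac12\mathcal R_0\cup\frac12(\mathcal R_0+1)$ is at distance at least $1/M$ from $\mathcal R$. Then the $M^2$ numbers $a_1+b'a_2$ are $\varrho/M$ separated. Take $\mathcal A'=\frac12(\mathcal A+b'\mathcal A)$.

Otherwise every such $b'$ is within $1/M$ of $\mathcal R_0$. The number $\Delta=\sup_{y\in[0,1]}\operatorname{dist}(y,\mathcal R_0)$ then satisfies $\Delta\le\Delta/2+1/M$. So $\mathcal R_0$ has a $1/M$-separated subset $\mathcal R_1$ with $\asymp M$ elements. Take $\mathcal A'=\frac12(\mathcal A+\frac\varrho2\mathcal R_1)$, noting that $\varrho\in\mathcal A-\mathcal A$. ∎

**Proposition 4.7.** *If a sharp cascade has profile $u(t)=dt$ on $[0,1]$, then $\liminf L/a\ge1$.*

*Proof.* Suppose that $a\ge\alpha L$, where $1<\alpha\le2$. Lemma 4.3 and a covering argument give
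$$\sup_x\rho^E_{B_t}(x)\lessapprox2^{-ntL}\tag{4.9}$$
uniformly for real $t\in[0,1]$. Letting $s\to0$ in Corollary 4.5, we also get $\nu(B_t)\le nt$ generically for every dyadic $t\in(0,1)$.

Fix a small dyadic $s>0$ and put $\delta=2^{-sa}$. Constants $C$ below may depend on $d$, $\alpha$ and the number of operations performed, but not on $s$.

*Step 1. A pool of directions.* Apply Lemma 4.4 at level $1/2$, after making $\mathcal Q_s$ $\eta$-diffuse with $\eta=2^{-c_1dsL}$. Call $x$ and $\sigma$ *adjacent* if $(x,\sigma)\in\mathcal P$. In that case
$$\nu_x(T_\sigma)\le\tfrac{n+1}2+o(1).$$

Sample $M_0=\lfloor\eta^{-1/(2n)}\rfloor$ cubes from $\mathcal S$, independently and in proportion to mass. The expected density of adjacent pairs is $\gtrapprox1$. The probability that some $n$ cubes are not $\delta$-independent is $\lessapprox\eta^{1/2}$. Fix a sample in which all $n$-tuples are $\delta$-independent and the density is $\mu\gtrapprox1$.

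We now use dependent random choice (see [FS]). Choose $r^2$ independent uniform points of $E$ and retain the cubes adjacent to all of them. The expected number retained is at least $\mu^{r^2}M_0$. The expected number of retained $r$-subsets whose common neighborhood has measure below $M_0^{-1/r}|E|$ is at most one. Delete a cube from each such subset, and let $r\to\infty$ slowly. We obtain a pool $\mathcal V$ with
$$\#\mathcal V=2^{(c_2s+o(1))L},\qquad c_2=\frac{c_1d}{2n},$$
in which *any* bounded number of cubes have a large common neighborhood. Fix $n$ of them and call their directions the *frame*.

*Step 2. Constructible subspaces.* For a subspace $V\subset\mathbb R^n$ and small $y\ge0$, put
$$K_V(y)=B_{1/2}+(V\cap B_{1-y}).$$
If $V=\mathbb Rv_\sigma$, then $K_V(0)$ is comparable to $T_\sigma$.

Call a pair $V,W$ *stable* if every unit vector of $V+W$ is a sum of vectors in $V$ and $W$ of length at most $\delta^{-C}$. A subspace is *constructible* if it arises from the lines $\mathbb Rv_\sigma$, $\sigma\in\mathcal V$, by at most $C$ sums and intersections of stable pairs. We claim that each constructible $V$ satisfies
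$$\nu(K_V(Cs))\le\tfrac12(n+\dim V)+Cs\quad\text{on a large set}.\tag{4.10}$$

Work on the common neighborhood of the frame and of the cubes used in the construction. Every proper subspace is at distance $\gtrsim\delta^d$ from some frame vector. Consequently, for any $V$, adding $n-\dim V$ suitable frame tubes to $K_V(y)$ produces a body containing $B_{1-y-Cs}$. By (4.4) and (4.9), each addition increases $\nu$ by at most $\frac12+o(1)$. Thus, generically on this neighborhood,
$$\nu(K_V(y))\ge\tfrac12(n+\dim V)-ny-Cs.\tag{4.11}$$
For a stable pair, (4.4) also gives, generically,
$$\nu(K_{V\cap W}(y))+\nu(K_{V+W}(y+Cs))\le\nu(K_V(y))+\nu(K_W(y)).$$
Use (4.11) on either term on the left, together with $\dim(V\cap W)+\dim(V+W)=\dim V+\dim W$. The bound (4.10) then passes from $V,W$ to both $V\cap W$ and $V+W$. This proves the claim.

*Step 3. Many constructible lines.* We use the classical constructions of von Staudt. Scale the frame to a basis $e_1,\ldots,e_n$ in which one further pool direction equals $\sum e_i$. By independence, the change of basis and its inverse have norm $\delta^{-O_d(1)}$. Stability can therefore be checked in these coordinates. All coordinate subspaces are constructible.

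For $i\ne j$, put $\ell_{ij}(b)=\mathbb R(e_i-be_j)$ and $W_{ij}=\operatorname{span}(e_k:k\ne i,j)$. For a pool direction $v=\sum v_ie_i$ outside the frame, and for distinct $i,j,k$, we have
$$\begin{aligned}
\ell_{ij}(-v_j/v_i)&=(\mathbb Rv+W_{ij})\cap\operatorname{span}(e_i,e_j),\\
\ell_{ik}(bb')&=(\ell_{ij}(b)+\ell_{jk}(b'))\cap\operatorname{span}(e_i,e_k),\\
\mathbb R\Big(e_1-\sum_{i\ge2}b_ie_i\Big)&=\bigcap_{i\ge2}(\ell_{1i}(b_i)+W_{1i}),\\
\ell_{12}(b+b')&=\big(\mathbb R(e_1-be_2-e_3)+\ell_{32}(b')\big)\cap\operatorname{span}(e_1,e_2).
\end{aligned}\tag{4.12}$$
Also $\ell_{ij}(1/b)=\ell_{ji}(b)$. When the scalars have modulus at most $\delta^{-C}$, all pairs in (4.12) are stable. Indeed, the required decompositions involve division only by coordinates $v_i$, and these have modulus at least $\delta^C$.

Call $b$ *constructible* if all the lines $\ell_{ij}(b)$ are. The first two identities show that $-1$ and $1$ are constructible, and that one constructible line $\ell_{ij}(b)$ yields all the others. Constructible numbers are thus closed under a bounded number of arithmetic operations with divisors of modulus at least $\delta^C$.

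By independence, the numbers $-v_2/v_1$ have modulus at most $\delta^{-O_d(1)}$ and gaps at least $\delta^{O_d(1)}$. Map them affinely to $[0,1]$, sending their extremes to $0$ and $1$, and apply Lemma 4.6 a fixed number $j$ of times. We obtain a set $\mathcal B\subset[0,1]$ of constructible numbers with
$$M:=\#\mathcal B=2^{(2^jc_2s+o(1))L},\qquad\text{smallest gap}\gtrsim_j\delta^{C_1}/M,$$
where $C_1$ depends only on $d$. The divisions are permitted because $L\le a$ implies $M\le\delta^{-C}$.

Choose $b_2,\ldots,b_n$ independently and uniformly from $\mathcal B$, and let $v$ be the unit vector along $e_1-\sum b_ie_i$. The line $\ell=\mathbb Rv$ is constructible. For every unit vector $\zeta$ and every $r>0$,
$$\mathbb P(|\zeta\cdot v|\le r)\lesssim_j\delta^{-C_2}r+M^{-1},\tag{4.13}$$
where $C_2$ depends only on $d$. To verify this, note that $\max_i|\zeta\cdot e_i|\ge\delta^{O_d(1)}$. If some $i\ge2$ attains this maximum within a factor $2n$, fix the other variables and use the gaps of $\mathcal B$. Otherwise the term $\zeta\cdot e_1$ dominates, and $|\zeta\cdot v|\ge\delta^{O_d(1)}$.

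*Step 4. A Fourier estimate.* Choose an integer $k$ with $\alpha(k-C_2)\ge k+1$, and then $j$ with $2^jc_2\ge k+1$. Neither choice depends on $s$. Put $w=ks$ and, for $t+w\le1$,
$$T^t=B_t+(\ell\cap B_{t+w}).$$
Majorize $\mathbf 1_{T^t}$ by a nonnegative function with spectrum in a bounded dilate of the dual box. Plancherel's theorem gives
$$\int_E\rho^E_{T^t}\lesssim\int_{|\zeta|\lesssim2^{-ta},\ |\zeta\cdot v|\lesssim2^{-(t+w)a}}|\widehat{\mathbf 1_E}(\zeta)|^2\,d\zeta.$$

For $0\le y\le w$, (4.9) bounds the integral of $|\widehat{\mathbf 1_E}|^2$ over $|\zeta|\lesssim2^{-(t+y)a}$ by $\lessapprox2^{-n(t+y)L}|E|$. Split the frequencies into $O(a)$ dyadic annuli and the central ball, and apply (4.13). Since $a\ge\alpha L$ and $\alpha\le n$,
$$\mathbb E\int_E\rho^E_{T^t}\lessapprox|E|\max_{0\le y\le w}2^{-n(t+y)L}\min\{1,\,2^{-(w-y-C_2s)a}+M^{-1}\}\lessapprox|E|\,2^{-(nt+w+s)L}.$$
We can therefore fix $\ell$ so that, generically, $\nu(T^{t_i})\ge nt_i+w+s$ for all $t_i=\frac12+iw\le1-w$.

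Put $K^i=B_{1/2}+(\ell\cap B_{t_i})$. Apply (4.4) to $K^{i+1}$ and $B_{t_i}$. Generically,
$$\nu(K^{i+1})\ge\nu(K^i)+\nu(T^{t_i})-\nu(B_{t_i})\ge\nu(K^i)+w+s.$$
Summing these inequalities gives
$$\nu(K_\ell(Cs))\ge\frac n2+\Big(\frac12-Cs-ks\Big)\Big(1+\frac1k\Big).$$
For small $s$, this contradicts (4.10). ∎

### 4.4. Proof of Proposition 2.3

Suppose that there is a sequence of counterexamples with $A\to\infty$ and $\kappa$ fixed.

*Step 1. Choice of a level set.* For the cubes $\sigma$ of side $2^{-\lfloor a\rfloor}$, put $F_{i,\sigma}=m_{i,\sigma}^{-1}|f_{i,\sigma}|^2*\omega_\sigma$. For each integer $0\le l\le a^2$, delete at most $2^l$ slabs to obtain a $2^{-l}$-diffuse family $\mathcal S_l$ for $f_1$. Let $\Xi_l$ be given by Lemma 3.2. The functions $F_{i,\sigma}$ and $2^{c_0l}\Xi_l$ have $L^q$ norm $O(D^2)$.

The increasing functions
$$\Phi_\lambda(y)=y^q\min\{y/\lambda^2,\lambda^2/y\}^{1/a}$$
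satisfy $\sum_\lambda\Phi_\lambda(y)\lesssim ay^q$. Since $\sum\lambda^p|X_\lambda|>a^{-1}D^p$, there is $\lambda$ with $|X_\lambda|>0$ and
$$\lambda^p|E_\lambda|+\sum_{i,\sigma}m_{i,\sigma}\int\Phi_\lambda(F_{i,\sigma})+\sum_l\int\Phi_\lambda(2^{c_0l}\Xi_l)\lesssim a^4\lambda^p|X_\lambda|.\tag{4.14}$$
Divide the $f_i$ by $\lambda$ and $F_{i,\sigma},g,\Xi_l$ by $\lambda^2$, keeping the masses unchanged. We may then write $\lambda=1$.

*Step 2. Two sharp cascades.* Take a power of two $J\asymp\sqrt A$, and use cubes of side $2^{-\lfloor ta\rfloor}$ at level $t$. Start with $\tilde h_\sigma=f_{1,\sigma}$ at level $1$. At each level, pruning decomposes $\sum\tilde h_\sigma$ according to the possible dyadic values of $\Lambda_t$.

Only $O(a)$ values matter. By (3.1), the amplitudes below $2^{-Ca}$ contribute at most $2^{-a}$ pointwise. At level $1$, (4.14) shows that the amplitudes above $2^{Ca}$ contribute a function with squared $L^2$ norm at most $2^{-a}|X_1|$. At the other levels, (4.3) and the Cauchy–Schwarz inequality bound all amplitudes by $C^J2^{da/2}\Lambda_1$.

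Select one amplitude at each level by pigeonholing, and then do the same for $f_2$. We obtain $E\subset X_1$ with $|E|\ge a^{-CJ}|X_1|$ such that, for both cascades and all levels,
$$\Big|\sum_{\sigma\in\mathcal Q_t}h_{i,\sigma}\Big|\ge a^{-CJ}\quad\text{on }E.\tag{4.15}$$
Put
$$L=\max\Big\{A\log a,\ \max_{i,t}|\log\Lambda_{i,t}|\Big\}.$$
The parameters satisfy the conventions of Subsection 4.2. By (4.14) and (4.15), both cascades are sharp on $E$. Let $u_1,u_2$ be their profiles. Since $|E_1|\lessapprox|E|$, (4.2) shows that generically
$$\nu_x(B_t)=\beta_x(ta)/L.\tag{4.16}$$

By (4.7), $u_1\le qu_2$ and $u_2\le qu_1$. Write $u=u_1$. If $u(1)=0$, then Lemma 4.2(i) forces $L=A\log a$ eventually, and condition (a) contradicts (4.7). Hence $u(1)>0$.

*Step 3. The profile is positive on $(0,1]$.* Let $t\le1/2$ be dyadic. Apply Lemma 4.4 to the two cascades in turn. This gives cubes $\sigma_1,\sigma_2$ with $\nu(T_{\sigma_i})\le qu_i(t)+o(1)$ on a common large set.

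Let $e$ be the unit vector along $c_{\sigma_1}-c_{\sigma_2}$. By the separation hypothesis, a $C_\kappa$-dilate of $T_{\sigma_1}+T_{\sigma_2}$ contains the box $Z$ with length $2^{2ta}$ in direction $(e,0)$ and unit width in the other directions. By (4.4), $\nu(Z)\le Cu(t)+o(1)$ on a large set.

Put $\phi=\sum_{\mathcal Q_{2t}}h_{1,\sigma}$, and split it into pieces $\phi_S$ along consecutive slabs perpendicular to $e$. These pieces are locally orthogonal on translates of $Z$. By (4.15) and Lemma 3.1(i),
$$2^{-Cu(t)L}|E|\lessapprox\int\Big(|\phi|^2*\frac{\mathbf 1_Z}{|Z|}\Big)^{p_1/2}\lesssim\Big(\sum_S\|\phi_S\|_{p_1}^2\Big)^{p_1/2}\lessapprox\Lambda_{1,2t}^{p_1-p}|E|.$$
Thus $u(2t)\le Cu(t)$. Since $u(1)>0$, we get $u(t)>0$ for all $t>0$.

*Step 4. We have $u(1/2)<u(1)$.* Suppose that equality holds. Put $l=\lfloor c_1u(1)L\rfloor$ and $\Lambda=\Lambda_{1,1}$. By (c), (4.7) and (4.16), there is a large set on which $g\le2^{-Au(1/2)L/2}$. Apply (4.5) to this set with $s=t=1$. Since $\Lambda^2\mathbf 1_{Y_\sigma}*\omega_\sigma\lesssim F_{1,\sigma}$, we obtain a large subset $E'$ on which
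$$\sum_{\sigma\in\mathcal S_l}|f_{1,\sigma}|^2*\omega_\sigma\gtrapprox\Lambda^2.$$

Both bounds persist on $E'+B_1$ up to constants, because $B_1$ has radius $2^a\le N$. As $A\to\infty$, Lemma 3.2 gives $\Xi_l\gtrapprox\Lambda^2$ there. Lemma 4.3 and (4.14) now yield
$$\Lambda^{-p}|E|\lessapprox|E'+B_1|\lessapprox2^{-c_0lq}\Lambda^{-p}|E|,$$
a contradiction.

*Step 5. The profile has full slope.* Extend $u$ to a nondecreasing function on $[0,1]$. Let $S$ be the closed set of points near which $u$ is not constant. Step 3 shows that $0\in S$. By Lemma 4.2(ii) and Corollary 4.5,
$$u(t_1+t')+\gamma u(t_1+t'/2)+2u(t_1+t/2)\le(3+\gamma)u(t_1+t).\tag{4.17}$$
This holds for dyadic parameters with $u(t_1+s)>u(t_1)$, $s\le t$ and $0<t'\le2t-ds$, provided all arguments lie in $[0,1]$.

If $t_0\in S$, we may let $t_1\to t_0$ and $s\to0$. For all but countably many $t\in(0,(1-t_0)/2)$, this gives
$$u(t_0+2t)-u(t_0+t)\le2\big(u(t_0+t)-u(t_0+t/2)\big).\tag{4.18}$$

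Suppose that $t_0\in S\cap[0,1/2)$ and that the left side of (4.18) is $o(t)$ as $t\downarrow0$. Iterating (4.18) shows that $u$ is constant on $(t_0,1)$. Taking $t'=1-t_1$ and $t=3t'/4$ in (4.17) shows that $u(1)$ equals the same constant. This contradicts Step 4.

It follows that no component of $[0,1]\setminus S$ begins before $1/2$. It also follows that $u'(t_0)>0$ at every point $t_0\in(0,1/2)$ where $u$ is differentiable.

Fix such a point, and let $\vartheta=\lim L/a$. For small $b\in2^{-\mathbb N}$, choose a dyadic $t_1$ with $|t_1-t_0|\le b$, and apply Lemma 4.2(ii) to $[t_1,t_1+b]$. Replace the parameters $(a,L,J)$ by
$$(ba,\ bLu'(t_0)/d,\ bJ).$$
The resulting profiles on $[0,1]$ tend uniformly to $t\mapsto dt$ as $b\to0$. A diagonal choice gives a sharp cascade with exactly this profile. Proposition 4.7 yields $\vartheta u'(t_0)\ge d$.

Since $u$ is nondecreasing, integration gives $\vartheta u(t)\ge dt$ for $t\le1/2$. By Lemma 4.3 and (4.16), on a large subset of $E$,
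$$\beta_x(a/2)\ge\big(u(1/2)+\gamma u(1/4)-o(1)\big)L\ge(n-o(1))\frac a2.$$
This contradicts condition (b) and proves the proposition. ∎
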